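\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\up}{\overline{\Delta}}
\newcommand{\mat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}
\title{Apollonian structure of sandpile limits on the triangular lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the quadratic growths attained by integer-valued superharmonic functions on the triangular lattice. This solves, for that lattice, a problem of Levine, Pegden and Smart, and makes the sandpile PDE explicit for every odd constant background. The answer is again governed by an Apollonian gasket, but the gasket lies on the hyperboloid $\det B=1$ instead of a plane. We show that the same set is universal: it describes every translation-invariant sandpile on $\Z^2$ containing the nearest-neighbor edges, planar or not, in the limit where the maximal stable state is perturbed on a sparse sublattice. Additional results include explicit scaling-limits of second-order harmonic sandpile dynamics on ellipses, a counting criterion for integer superharmonic functions in any dimension, and a description of the gasket by bijections of $\Z^2$ that are gradients of strictly convex functions. Even backgrounds on the triangular lattice remain open.
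\end{abstract}

\section{Introduction}
\subsection{Background}
Let $E=-E$ be a finite generating subset of $\Z^d\setminus\{0\}$. We join each $x\in\Z^d$ to the vertices $x+e$, $e\in E$, and write
\[
\Delta u(x)=\sum_{e\in E}\bigl(u(x+e)-u(x)\bigr).
\]
For a finite domain $\Omega\subset\Z^d$, let $\Delta_\Omega$ be this operator acting on functions extended by zero. The sandpile group is $G_\Omega=\Z^\Omega/\Delta_\Omega\Z^\Omega$. Each of its classes contains exactly one recurrent configuration of the sandpile model \cite{BTW,Dhar}.

Lang and Shkolnikov conjectured that recurrent configurations, and their motion under harmonic fields, have scaling-limits as the domain grows \cite{LS1}. They approached the matter algebraically, through monomorphisms between sandpile groups \cite{LS2}. The analytic approach goes back to Pegden and Smart \cite{PS}, who proved that the single-source sandpile converges to the solution of a nonlinear elliptic equation. Convergence on the triangular lattice was proved by Aliev and Kalinin \cite{AK}.

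This \emph{sandpile PDE} reads $D^2u\in\partial\Gamma$, where $\Gamma$ is the following set. For a real symmetric matrix $A$, put $q_A(x)=\frac12x\cdot Ax$. Given a periodic function $b:\Z^d\to\Z$, call $u:\Z^d\to\Z$ a \emph{supersolution} if $\Delta u\le b$, and define
\[
\Gamma(E,b)=\{A:\ \text{some supersolution equals } q_A+o(|x|^2)\}.
\]
A background of $h$ grains corresponds to $b=|E|-1-h$. The elements of $\Gamma(E,0)$ are called \emph{integer superharmonic matrices}.

Levine, Pegden and Smart showed that, on the square lattice, $\Gamma$ consists of a half-space together with cones erected over the discs of an Apollonian packing \cite{LPS2}. This explained the fractals seen in sandpiles \cite{LPS1}. Their proof builds a function for each circle by an elaborate recursion. They posed the problem of describing the integer superharmonic matrices of other periodic graphs \cite[Section 1.4]{LPS2}. To our knowledge, the only further published case is the directed $F$-lattice, for which Bou-Rabee found a periodic union of congruent cones \cite{BR}.

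\subsection{The triangular lattice (main result)}
All matrices below are symmetric unless they describe a change of basis or a Jacobian. We write $A\le B$ ($A<B$) if $B-A$ is positive semidefinite (definite). The triangular lattice is given by
\[
E_\triangle=\{\pm e_1,\pm e_2,\pm e_3\},\qquad e_1=(1,0),\quad e_2=(0,1),\quad e_3=(-1,-1).
\]
On it, $\Delta q_A$ is the constant $\tau(A)=\sum_i e_i\cdot Ae_i$.

Call a matrix a \emph{peak} if it has the form $S/n$, where $n\ge1$ is an integer and $S\ge0$ is a nonzero integer matrix with $\det S=n(n-1)$. Put
\[
\cB=\{B>0:\det B\ge1\}\ \cup\ \{B: B\ge P\text{ for some peak }P\}.
\]

\begin{theorem}\label{main}
A matrix $A$ is integer superharmonic on the triangular lattice if and only if $Q-A\in\cB$ for some integer matrix $Q$ with $\tau(Q)=2$.

It suffices to test a single $Q$, chosen such that the three numbers $e_i\cdot(Q-A)e_i$ differ pairwise by at most one.
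\end{theorem}

To see the circles, identify the hyperboloid $\cH=\{B>0:\det B=1\}$ with the upper half-plane by
\begin{equation}\label{chart}
B=\frac1\alpha\begin{pmatrix}1&\beta\\ \beta&\alpha^2+\beta^2\end{pmatrix}
\ \longleftrightarrow\ \beta+i\alpha .
\end{equation}
Expanding $\det(B-S/n)$ shows that $\{B\in\cH:B>S/n\}$ is the open disc (or half-plane)
\begin{equation}\label{disc}
S_{11}(\alpha^2+\beta^2)-2S_{12}\beta-(2n-1)\alpha+S_{22}<0.
\end{equation}
On its boundary, $B-S/n$ is positive semidefinite of rank one. The three peaks
\[
P_1=\mat{0&0\\0&1},\qquad P_2=\mat{1&0\\0&0},\qquad P_3=\mat{1&-1\\-1&1}
\]
give the line $\alpha=1$ and the Ford circles at $0$ and $-1$. These bound a closed curvilinear triangle $T\subset\cH$ with vertices $P_i+P_j$, $i\ne j$. We fill $T$ with circles in the Apollonian manner and call them the \emph{inner circles}. The \emph{gasket} $\cG$ is what remains of $T$ when their open discs are removed.

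Every inner circle belongs to a peak, the first ones being $\frac14\mat{4&-2\\-2&4}$ and $\frac19\mat{9&-3\\-3&9}$. The proof shows that only these peaks and $P_1,P_2,P_3$ are needed in Theorem~\ref{main}, and that each of them gives a maximal element $Q-P$. Thus one period of $\partial\Gamma(E_\triangle,0)$ consists of a copy of $\cG$, the cones over the inner circles, and three conical sectors. Along the gasket, the sandpile PDE is the Monge--Amp\`ere equation $\det(Q-D^2u)=1$, whereas on the square lattice it is Poisson's equation.

\subsection{Scaling-limits of recurrent configurations}
Fix an integer matrix $Q$ with $\tau(Q)=2$. There is an integer-valued polynomial with Hessian $Q$, and its Laplacian is $2$. Hence
\begin{equation}\label{shift}
\Gamma(E_\triangle,2j)=\Gamma(E_\triangle,0)+jQ\qquad(j\in\Z),
\end{equation}
and Theorem~\ref{main} covers every odd background $h$.

As an application, let $C>0$ and consider the ellipses $\Omega_r=\{x\in\Z^2:q_C(x)<r^2\}$ in the triangular lattice. Let $M$ be a real matrix with $\tau(M)=0$, so that $q_M$ is harmonic. Denote by $s_r$ the recurrent configuration equivalent to
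\[
x\mapsto h+\Bigl\lfloor\sum_{y\sim x,\ y\notin\Omega_r}q_M(y)\Bigr\rfloor .
\]
When $M$ moves along a line through the origin, this is the second-order harmonic sandpile dynamics of \cite{LS1}, started from the class of $h$.

\begin{corollary}\label{dynamics}
Let $h$ be odd, and let $\rho$ be the largest real number such that $M+\rho C-\frac{5-h}{2}Q$ satisfies the condition of Theorem~\ref{main}. As $r\to\infty$, the configurations $s_r$, rescaled to $\{q_C<1\}$, converge weakly-$*$ to the constant $h+\rho\,\tau(C)$.
\end{corollary}

For example, the recurrent representative of the all-ones configuration on a Euclidean disc, $C=\mat{2&-1\\-1&2}$, has limiting density $4$. The sandpile identity on ellipses of the square lattice was studied in \cite{Mel}.

Every integer matrix has even $\tau$, so no analogue of \eqref{shift} connects the two parities. Our results therefore do not determine the limit of the identity on the triangular lattice.

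\begin{question}
What is $\Gamma(E_\triangle,1)$?
\end{question}

\subsection{A universal limit for sparse periodic backgrounds}
The set $\cB$ is invariant under $B\mapsto g^TBg$, $g\in GL_2(\Z)$, so its definition does not single out the triangular lattice. It appears for other graphs as well, including the square lattice. Add one grain to the maximal stable configuration at each point of $N\Z^2$. This background corresponds to $b=-\mathbf 1_{N\Z^2}$.

\begin{theorem}\label{universal}
Let $E\subset\Z^2$ contain $\pm e_1,\pm e_2$, and put $\Gamma_N=\Gamma(E,-\mathbf 1_{N\Z^2})$. If $B\in\cB$, then $-B/N\in\Gamma_N$ for every $N$. If $B\notin\cB$, then $-B/N\notin\Gamma_N$ for all sufficiently large $N$.
\end{theorem}

Sparse perturbations of the maximal stable configuration produce tropical curves \cite{KS}. Their behavior for many perturbation points has recently been linked to the Monge--Amp\`ere equation \cite{KLSS,LuS}. That equation corresponds to the first set in the definition of $\cB$. Theorem~\ref{universal} shows that, when the points form a lattice, it acquires Apollonian corrections which do not depend on the graph.

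\subsection{A counting criterion and rigid matchings}
The proofs rest on two results of independent interest. The first produces supersolutions without any explicit construction.

\begin{theorem}\label{count}
Let $L\subset\Z^d$ be a sublattice of finite index such that $b$ is $L$-periodic and $AL\subset\Z^d$. If
\[
\sum_{x\in\Z^d/L}\Bigl(\Delta q_A-b(x)+\tfrac12|E|-1\Bigr)<d,
\]
then $A\in\Gamma(E,b)$.
\end{theorem}

Call a function on $\Z^d$ or $\R^d$ \emph{tame with Hessian $B$} if $B$ is rational and the function is the sum of $q_B$, a linear function, and a function periodic under a finite-index sublattice of $\Z^d$. Call $B\in\cH$ \emph{rigid} if there is a smooth, uniformly convex, tame $\psi:\R^2\to\R$ with Hessian $B$ and $\nabla\psi(\Z^2)=\Z^2$. The bijection $\nabla\psi$ is then a matching of $\Z^2$ with itself that is optimal for quadratic cost and has no ties.

\begin{theorem}\label{rigid}
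The closure in $\cH$ of the set of rigid matrices is the union of the $GL_2(\Z)$-images of $\cG$.
\end{theorem}

\section{Overview of the proofs}
In Section~\ref{s:barriers} we show that every rational matrix admits a supersolution or a real-valued obstruction, called a barrier. A topological argument then gives Theorem~\ref{count}.

In Section~\ref{s:matchings} we apply a partial Legendre transform, the classical device that linearizes the planar Monge--Amp\`ere equation. It turns a rigid matching into a configuration of particles on $\Z^2$. Exchanging particles and holes gives a symmetry which, together with $GL_2(\Z)$, generates a group containing the Apollonian group. This yields Theorem~\ref{rigid}.

Section~\ref{s:triangle} is specific to the triangular lattice. We show that a rigid matching with Hessian in $T$ maps elementary triangles to unimodular triangles, and we use this structure to rule out supersolutions. Sections~\ref{s:main} and \ref{s:limits} assemble the proofs of Theorems~\ref{main} and \ref{universal} and of Corollary~\ref{dynamics}. We do not use the main theorem of \cite{LPS2}.

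\section{Supersolutions and barriers}\label{s:barriers}
Fix $E$ and $b$, and write $\Gamma=\Gamma(E,b)$. A pointwise minimum of supersolutions, if finite, is a supersolution. The first lemma adapts an argument from \cite[Section 3]{LPS2}.

\begin{lemma}\label{closed}
The set $\Gamma$ is closed, and $A\le A'\in\Gamma$ implies $A\in\Gamma$.
\end{lemma}
\begin{proof}
It suffices to show that $A\in\Gamma$ if, for each $\varepsilon\in(0,1)$, there is a supersolution $u$ such that $v=u-q$ is bounded below, where $q=q_{A-\varepsilon I}$. The constants below do not depend on $\varepsilon$.

Choose $x_0$ with $v(x_0)\le\inf v+1$. Since $\Delta v$ is bounded above, $v\le\inf v+C$ on a fixed-size box around $x_0$ which contains a full period of $b$. Given $a\in\Z^d$, translate $u$ by a period of $b$ so that this box covers $a$. After adding an affine function with integer coefficients, we obtain a supersolution $u_a$ with
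\[
u_a(x)\ge q(x)-C|x-a|,\qquad u_a(a)\le q(a)+C.
\]
The supersolution $\min_a(u_a+\lceil C|a|\rceil)$ differs from $q$ by at most $C'(1+|x|)$. A pointwise subsequential limit as $\varepsilon\to0$ shows that $A\in\Gamma$.
\end{proof}

For a real-valued function $w$, put
\[
\up w(x)=\sum_{e\in E}\lceil w(x+e)-w(x)\rceil .
\]
If $\up w\le b$, then $\lceil w\rceil$ is a supersolution. We call a tame $w$ a \emph{barrier} if $\up w\ge b+1$ everywhere. Barriers play the role that acyclic orientations play in \cite{BN}.

\begin{lemma}\label{alternative}
\begin{enumerate}
\item[(a)] If there is a barrier with Hessian $A$, then no $A'>A$ lies in $\Gamma$.
\item[(b)] Let $A\notin\Gamma$, and let $L$ be a finite-index lattice of periods of $b$ with $AL\subset\Z^d$. Then there are $L$-periodic functions $f_p$, depending continuously on $p\in\R^d$, such that every $q_A+p\cdot x+f_p$ is a barrier.
\end{enumerate}
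\end{lemma}
\begin{proof}
(a) Let $w$ be the barrier and let $u=q_{A'}+o(|x|^2)$ be integer-valued. Then $u-w$ attains its minimum at some $x$, and $\Delta u(x)\ge\up w(x)>b(x)$.

(b) For an $L$-periodic $f$, let $\Phi_pf(x)$ be the least real $t$ with
\[
\sum_{e\in E}\bigl\lceil q_A(x+e)-q_A(x)+p\cdot e+f(x+e)-t\bigr\rceil\le b(x).
\]
Replacing $x$ by $x+\ell$, $\ell\in L$, changes the terms by the integers $A\ell\cdot e$, whose sum is zero. Thus $\Phi_pf$ is $L$-periodic. The map $\Phi_p$ is monotone, commutes with the addition of constants, and is jointly continuous in $(p,f)$. For $w=q_A+p\cdot x+f$, we have $\up w(x)\le b(x)$ if and only if $\Phi_pf(x)\le f(x)$.

Let $Wf(x)$ be the average of $f$ over the neighbors of $x$. For fixed $p$, the difference $\Phi_pf-Wf$ is bounded uniformly in $f$. Moreover, $I-W$ is invertible on $L$-periodic functions modulo constants. By Brouwer's theorem, the map $f\mapsto(I-W)^{-1}(\Phi_pf-Wf)$ has a fixed point in this quotient. That is, $\Phi_pf=f+\lambda$ for some constant $\lambda$. Since $A\notin\Gamma$, we have $\lambda>0$.

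The inequality $\Phi_pf>f$ persists for nearby $p$. Hence there are a locally finite partition of unity $(\chi_i)$ on $\R^d$ and functions $f^i$ such that $\Phi_pf^i>f^i$ whenever $\chi_i(p)>0$. By monotonicity, the continuous family $f_p=\max_i(f^i+\log\chi_i(p))$ satisfies $\Phi_pf_p>f_p$.
\end{proof}

The next argument is an elementary counterpart of a classical fact: a $d$-dimensional abelian subvariety of the Jacobian of a genus $g$ curve meets every translate of the locus of effective divisors of degree $g-d$.

\begin{proof}[Proof of Theorem~\ref{count}]
Suppose that $A\notin\Gamma$, and let $w_p=q_A+p\cdot x+f_p$ be the barriers from Lemma~\ref{alternative}. Choose an oriented representative of each of the $m=\frac12|E|\,[\Z^d:L]\ge d$ edges modulo $L$. Let $F(p)\in\R^m$ list the increments of $w_p$ along these edges.

The number $\lceil s\rceil+\lceil-s\rceil$ is $0$ for $s\in\Z$ and $1$ otherwise. Therefore
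\[
\sum_{x\in\Z^d/L}(b(x)+1)\le\sum_{x\in\Z^d/L}\up w_p(x)=\sum_{x\in\Z^d/L}\Delta q_A+m-\#\{j:F_j(p)\in\Z\}.
\]
By hypothesis, it follows that at most $d-1$ coordinates of $F(p)$ are integers.

Write $F_j=n_j+\theta_j$ with $n_j\in\Z$ and $|\theta_j|\le\frac12$, and let $\delta(p)>0$ be the $d$-th smallest of the numbers $|\theta_j|$. Define
\[
\tilde F_j=n_j+\tfrac12\max\bigl(-1,\min(1,\theta_j/\delta)\bigr).
\]
Then $\tilde F$ is continuous and at bounded distance from $F$. At most $d-1$ of its coordinates lie outside $\Z+\frac12$. Its image is thus contained in countably many affine subspaces of dimension $d-1$.

Summing the increments of $w_p$ along a path from $0$ to $\ell\in L$ gives $q_A(\ell)+p\cdot\ell$. Hence there is an affine map $\Pi:\R^m\to\R^d$ with $\Pi F(p)=p$. The continuous map $\Pi\tilde F$ is at bounded distance from the identity, so it is surjective by Brouwer's theorem. But its image has measure zero.
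\end{proof}

\section{Rigid matchings and the Apollonian packing}\label{s:matchings}
Call a tame function $\varphi:\Z^2\to\R$ with Hessian $B>0$ \emph{separating} if no point of $\Z^2$ minimizes $\varphi(X)-m\cdot X$ for two different $m\in\Z^2$. If $B$ is rigid, the restriction of $\psi$ to $\Z^2$ is separating.

\begin{lemma}\label{smooth}
Suppose that there is a separating function with Hessian $B$. Then there are $\varepsilon>0$ and a smooth, uniformly convex, tame $\psi$ with Hessian $B$ such that, for every $m\in\Z^2$:
\begin{enumerate}
\item[(i)] the point $X_m=(\nabla\psi)^{-1}(m)$ lies in $\Z^2$;
\item[(ii)] $\psi(X)-m\cdot X-\varepsilon|X-X_m|^2$ is constant on a ball of fixed radius around $X_m$.
\end{enumerate}
If $\det B=1$, then $\nabla\psi(\Z^2)=\Z^2$, so $B$ is rigid.
\end{lemma}
\begin{proof}
Let $\varphi$ be separating, and let $L$ be a finite-index lattice of periods of its periodic part with $BL\subset\Z^2$. Choose minimizers $X_m$ of $\varphi(X)-m\cdot X$ such that $X_{m+B\ell}=X_m+\ell$ for $\ell\in L$. Put $\lambda_m(X)=\varphi(X_m)+m\cdot(X-X_m)$.

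For $m'\neq m$, the gap $\lambda_m(X_m)-\lambda_{m'}(X_m)$ is positive because $\varphi$ is separating. It equals $q_B(X_m-X_{m'})+O(1+|X_m-X_{m'}|)$. By periodicity, it is thus at least $c|X_m-X_{m'}|^2$ for some fixed $c>0$. For small $\varepsilon$, the locally finite maximum
\[
\max_m\bigl(\lambda_m(X)+\varepsilon|X-X_m|^2\bigr)
\]
therefore agrees with its $m$-th term on a ball of fixed radius around $X_m$. It is tame and uniformly convex. Convolving it with a small radial mollifier gives $\psi$.

The map $m\mapsto X_m$ induces an injection $\Z^2/BL\to\Z^2/L$. If $\det B=1$, this is a bijection.
\end{proof}

For a smooth, uniformly convex, tame $\psi$ with Hessian $B$, define
\begin{equation}\label{legendre}
w(p,y)=\min_{x\in\R}\bigl(\psi(x,y)-px\bigr),
\end{equation}
and let $x(p,y)$ be the minimizer. Then
\[
\partial_pw=-x(p,y),\qquad\nabla\psi\bigl(x(p,y),y\bigr)=(p,\partial_yw).
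\]
The function $x(p,y)$ is strictly increasing in $p$, and $\partial_yw$ is strictly increasing in $y$. A translation of $\psi$ by a period $\ell$ corresponds, up to affine functions, to a translation of $w$ by $((B\ell)_1,\ell_2)$. Hence $w$ is tame, with Hessian $-A(B)$, where
\[
A(B)=\frac1{B_{11}}\begin{pmatrix}1&-B_{12}\\-B_{12}&-\det B\end{pmatrix}.
\]
For any function $w$ on $\Z^2$, we abbreviate
\[
\xi(p,y)=w(p,y)-w(p+1,y),\qquad\eta(p,y)=w(p,y+1)-w(p,y).
\]
For \eqref{legendre}, these are the averages of $x$ and of $\partial_yw$ along unit segments.

\begin{lemma}\label{noseparating}
If $B>P$ for a peak $P$, there is no separating function with Hessian $B$.
\end{lemma}
\begin{proof}
Write $P=S/n$. Exchanging the coordinates if necessary, we may assume that $S_{11}>0$. We work on the square lattice with $b=1$. The matrix
\[
A(P)=\frac1{S_{11}}\begin{pmatrix}n&-S_{12}\\-S_{12}&1-n\end{pmatrix}
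\]
has trace $1/S_{11}$ and determinant $-S_{22}/S_{11}$. By the Smith normal form, the index of $L=\{\ell\in\Z^2:A(P)\ell\in\Z^2\}$ is the least common denominator of the entries and the determinant. It thus divides $S_{11}$. The sum in Theorem~\ref{count} is $[\Z^2:L]/S_{11}\le1$, so $A(P)\in\Gamma$.

Suppose that a separating function exists. Take $\psi$ from Lemma~\ref{smooth} and $w$ from \eqref{legendre}. At $(p,y)\in\Z^2$,
\[
\up(-w)=2+\#\bigl(\Z\cap(\xi(p-1,y),\xi(p,y))\bigr)-\#\bigl(\Z\cap[\eta(p,y-1),\eta(p,y)]\bigr).
\]
If an integer $q$ lies in the second interval, then $\partial_yw(p,t)=q$ for some $t\in(y-1,y+1)$. By Lemma~\ref{smooth}(i), $(x(p,t),t)\in\Z^2$. Thus $t=y$, the integer $q$ is unique, and the integer $x(p,y)$ lies in the first interval. Hence $\up(-w)\ge2$, and $-w$ is a barrier with Hessian $A(B)$.

Finally, $-q_{A(B)}(p,y)=\min_x(q_B(x,y)-px)$, and likewise for $P$. So $B>P$ gives $A(B)<A(P)$, contradicting Lemma~\ref{alternative}(a).
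\end{proof}

A \emph{pattern} with parameters $(\alpha,\beta)$ is a tame $w:\Z^2\to\R$ with Hessian $\mat{-\alpha&\beta\\\beta&\alpha}$, together with a set $K\subset\Z^2$ of particles, such that $\xi$ and $\eta$ never take integer values and
\begin{equation}\label{pattern}
\lfloor\xi(p,y)\rfloor-\lfloor\xi(p-1,y)\rfloor=\lfloor\eta(p,y)\rfloor-\lfloor\eta(p,y-1)\rfloor=\mathbf 1_K(p,y).
\end{equation}

\begin{lemma}\label{patterns}
For $\alpha>0$, the matrix \eqref{chart} is rigid if and only if there is a pattern with parameters $(\alpha,\beta)$.
\end{lemma}
\begin{proof}
Let $\nabla\psi(\Z^2)=\Z^2$. Define $w$ by \eqref{legendre}, and put $K=\{(\partial_1\psi(x,y),y):(x,y)\in\Z^2\}$. For integer $y$ and real $p$, the number $x(p,y)$ is an integer exactly when $(p,y)\in K$. For integer $p$ and real $y$, the same holds for $\partial_yw(p,y)$. Both functions are strictly increasing along the respective lines. Averaging them along unit segments shows that $(w,K)$ is a pattern.

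Conversely, let $(w,K)$ be a pattern with $\alpha>0$. By \eqref{pattern}, for each $(x,y)\in\Z^2$, the function $p\mapsto w(p,y)+px$ has a unique maximizer on $\Z$, and this sets up a bijection $(x,y)\mapsto(p,y)$ from $\Z^2$ to $K$. Let $\varphi(x,y)$ be the maximum. Then $\varphi$ is tame with Hessian \eqref{chart}. In the same way, minimizing $y\mapsto w(p,y)-qy$ gives a bijection $(p,q)\mapsto(p,y)$ from $\Z^2$ to $K$.

Let $(x,y)$ and $(p,q)$ correspond to the same particle. For all $(x',y')\in\Z^2$,
\[
\varphi(x',y')-px'-qy'\ge w(p,y')-qy'\ge w(p,y)-qy,
\]
with equality throughout exactly for $(x',y')=(x,y)$. So $\varphi$ is separating, and Lemma~\ref{smooth} applies.
\end{proof}

We recall some standard facts on Apollonian packings \cite{LMW,GLMWY}. Consider the packing generated by the lines $\alpha=0$ and $\alpha=1$ and the Ford circles at $0$ and $-1$. It contains the inner circles. It is the orbit of these four circles under the reflections in the four dual circles
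\[
\beta=0,\qquad\beta=-1,\qquad(\beta+\tfrac12)^2+\alpha^2=\tfrac14,\qquad(\beta+\tfrac12)^2+(\alpha-1)^2=\tfrac14 .
\]
The union of the inner circles is dense in $\cG$.

The condition $\det S=n(n-1)$ normalizes \eqref{disc} so that the entries of $c=(2n-1,S)$ are fixed multiples of the augmented curvature-center coordinates of the circle. The two circles tangent to three mutually tangent ones therefore satisfy $c+c'=2(c_1+c_2+c_3)$. The four initial circles are given by $(n,S)=(0,0)$ and $(1,P_i)$. By induction, $n$ and $S$ are integral for every circle of the packing. An inner circle has positive curvature and its center has $\alpha>0$, so $S_{11}>0$ and $n\ge1$. Thus every inner circle belongs to a peak.

\begin{proof}[Proof of Theorem~\ref{rigid}]
Let $\mathcal R$ consist of the rigid points of the upper half-plane together with $\mathbb Q\cup\{\infty\}$. Replacing $\psi$ by $\psi\circ g$ shows that $\mathcal R$ is invariant under $GL_2(\Z)$. This group contains the reflections in the first three dual circles.

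For rational $\beta$ and irrational $\theta$, the function $\beta py+\theta(p+y)$ with $K=\emptyset$ is a pattern with $\alpha=0$. By Lemma~\ref{patterns}, the finite points of $\mathcal R$ are thus exactly the parameters of patterns. If $(w,K)$ is a pattern with parameters $(\alpha,\beta)$, then
\[
w'=-w-\tfrac12p(p+1)+\tfrac12y(y+1),\qquad K'=\Z^2\setminus K
\]
is a pattern with parameters $(1-\alpha,-\beta)$, because $\xi'=p+1-\xi$ and $\eta'=y+1-\eta$. Hence $\mathcal R$ is invariant under $\alpha\mapsto1-\alpha$, and so also under the reflection in the fourth dual circle.

The set $\mathcal R$ is dense in the line $\alpha=0$, hence in the line $\alpha=1$, hence in the Ford circles. It is therefore dense in every circle of the packing. Its closure thus contains $\cG$ and all its $GL_2(\Z)$-images.

The images of $T$ and of the half-plane $\alpha>1$ cover $\cH$. So every remaining point of $\cH$ lies in an open disc \eqref{disc}. By Lemma~\ref{noseparating}, such a disc contains no rigid point.
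\end{proof}

The same description shows that the open discs are dense in $\cH$. Consequently,
\begin{equation}\label{dense}
\cB\subset\text{closure of }\{B\text{ rational}:B>P\text{ for some peak }P\}.
\end{equation}

\section{Rigid matchings on the triangular lattice}\label{s:triangle}
Throughout this section, $B\in T$ is rigid and does not lie on a side of $T$. By \eqref{chart},
\begin{equation}\label{obtuse}
e_i\cdot Be_i>1,\qquad e_i\cdot Be_j<0\quad(i\ne j).
\end{equation}
Let $\sigma=\nabla\psi:\Z^2\to\Z^2$ be the matching. The function $\sigma(X)-BX$ is periodic, and $(\sigma(Y)-\sigma(X))\cdot(Y-X)\ge1$ for $X\ne Y$. We first show that the signs in \eqref{obtuse} hold at every point, and not only on average.

\begin{lemma}\label{signs}
For $i\neq j$ and all $X\in\Z^2$, we have $e_i\cdot(\sigma(X+e_j)-\sigma(X))\le0$.
\end{lemma}
\begin{proof}
After a change of basis, we may take $(i,j)=(1,2)$. The sequence $y\mapsto\sigma_1(x,y)$ has average slope $B_{12}<0$, so it suffices to show that it is monotone. If it is not, it has a finite plateau which is a strict local maximum or minimum. Replacing $\psi(X)$ by $\psi(-X)$ if necessary, we may assume that
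\[
\sigma_1(x,y)=p\ \text{ for }y_1\le y\le y_2,\qquad\sigma_1(x,y)<p\ \text{ for }y=y_1-1,\ y_2+1.
\]
In the pattern from Lemma~\ref{patterns}, $\xi(p-1,y)<x$ on the plateau, and $\xi(p-1,y)>x$ in the two adjacent rows. The identity
\[
\xi(p-1,y+1)-\xi(p-1,y)=\eta(p-1,y)-\eta(p,y)
\]
then gives $\eta(p-1,y_1-1)<\eta(p,y_1-1)$ and $\eta(p-1,y_2)>\eta(p,y_2)$.

By \eqref{pattern}, column $p-1$ has at least as many particles in the rows $y_1,\dots,y_2$ as column $p$, which has one in each of these rows. Since $\sigma_1$ is strictly increasing along rows, we obtain $\sigma_1(x-1,y)=p-1$ on the plateau and $\sigma_1(x-1,y)<p-1$ in the two adjacent rows. We can thus iterate, and find $\sigma_1(x-k,y_1)=p-k$ for all $k\ge0$. This contradicts $B_{11}>1$.
\end{proof}

The \emph{weight} of an edge $XY$ of the triangular lattice is $(\sigma(Y)-\sigma(X))\cdot(Y-X)$. We call the edge \emph{light} if its weight is one, and \emph{heavy} if it is two. The linear symmetries of the lattice permute the three directions, so we describe heavy edges only in the direction $\mathbf d=-e_3=(1,1)$.

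\begin{lemma}\label{structure}
\begin{enumerate}
\item[(a)] Every edge is light or heavy.
\item[(b)] Two heavy edges with a common endpoint are collinear.
\item[(c)] If consecutive points of $X,X+\mathbf d,\dots,X+k\mathbf d$ are joined by heavy edges, then $\sigma-\mathrm{id}$ is constant on the square $X+\{0,\dots,k\}^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The boundary of an elementary triangle consists of the steps $e_1,e_2,e_3$ in some order. Let $D_j$ be the increment of $\sigma$ along the step $e_j$, and put $n_{ij}=e_i\cdot D_j$. The integer matrix $(n_{ij})$ has zero row and column sums and a positive diagonal. By Lemma~\ref{signs}, its other entries are nonpositive. Up to transposition, it therefore equals
\[
\begin{pmatrix}r+t+u&-r-u&-t\\-u&r+s+u&-r-s\\-r-t&-s&r+s+t\end{pmatrix}
\]
with integers $r,s,t,u\ge0$. The affine interpolation of $\sigma$ on the triangle has Jacobian determinant
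\[
n_{11}n_{22}-n_{12}n_{21}=r^2+r(s+t+u)+st+tu+us.
\]
As the diagonal is positive, this is at least one. Since $\sigma(X)-BX$ is periodic, its average over the triangles of a period is $\det B=1$. So it equals one on every triangle.

There are two possibilities. Either $r=1$ and $s=t=u=0$, and all three edges are light. Or $r=0$ and $(s,t,u)$ is a permutation of $(1,1,0)$. Then one edge is heavy, and the other two, with directions $e_i$ and $e_j$, are light and satisfy $n_{ij}=n_{ji}=0$. This proves (a). Applied to the two triangles adjacent to a heavy edge, it also proves (c) for $k=1$.

Heavy edges at an angle of $60^\circ$ would lie in one triangle, which is impossible. If they meet at $120^\circ$, the increment of $\sigma$ along the edge between them is orthogonal to both of their directions. It then vanishes, which is also impossible. This proves (b).

For $k\ge2$, the function $\sigma-\mathrm{id}$ takes a single value on the $k$ unit squares along the diagonal. The corners of these squares form the two neighboring diagonals, each of which thus consists of $k-1$ heavy edges. Part (c) follows by induction.
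\end{proof}

\begin{lemma}\label{upper}
Let $B'<B$. There is no $g:\Z^2\to\Z$ with $g=q_{B'}+o(|X|^2)$ and $\Delta g\ge2$ on the triangular lattice.
\end{lemma}
\begin{proof}
\emph{Step 1: an extremal potential.} For $\varphi:\Z^2\to\R$, put
\[
\delta_\varphi(X,Y)=\varphi(Y)-\varphi(X)-\sigma(X)\cdot(Y-X).
\]
The sum $\delta_\varphi(X,Y)+\delta_\varphi(Y,X)$ is the weight of $XY$. By strict convexity and periodicity, there is a $\kappa\in(0,\frac12)$ with $\delta_\psi\ge\kappa$ on all oriented edges.

Call a vertex \emph{free} if it lies on two heavy edges. Call $\varphi$ \emph{admissible} if it agrees with $\psi$ at all non-free vertices and $\delta_\varphi\ge\kappa$ on both orientations of every light edge.

Each vertex is joined to a non-free one by a light path of bounded length. Indeed, start at a free vertex with heavy direction $\mathbf d$ and walk in direction $e_1$. By Lemma~\ref{structure}, a step from such a vertex is light and ends on a heavy edge of direction $\mathbf d$. So all free vertices met have heavy direction $\mathbf d$. As $B_{11}>1$, the row contains heavy edges periodically, and the walk reaches a non-free vertex within one period.

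Admissible functions are therefore uniformly close to $\psi$. Their pointwise supremum is again admissible. We denote it by $\varphi$ and write $\delta=\delta_\varphi$. On light edges, $0<\delta<1$. On a heavy edge, Lemma~\ref{structure}(c) gives
\[
\delta(X,X+\mathbf d)=\delta(X,X+e_1)+\delta(X+e_1,X+\mathbf d).
\]
Hence $0<\delta<2$ on both orientations of heavy edges.

\emph{Step 2: the contact set.} Suppose that $g$ exists. Then $g-\varphi$ attains its maximum on a finite nonempty set. For a maximizer $X$ and a neighbor $Y$, the integer
\[
\gamma(Y)=g(Y)-g(X)-\sigma(X)\cdot(Y-X)
\]
is at most $\delta(X,Y)$, with equality exactly if $Y$ is also a maximizer. Thus $\gamma\le0$ along light edges and $\gamma\le1$ along heavy ones. On the other hand, $\sum_Y\gamma(Y)=\Delta g(X)\ge2$. So $X$ is free, and $\gamma=1$ along both of its heavy edges.

Assume that these edges have direction $\mathbf d$, and follow them as long as we meet maximizers. We obtain points $X_j=X_0+j\mathbf d$, $0\le j\le k+1$, joined by heavy edges, such that $X_1,\dots,X_k$ are maximizers and $X_0,X_{k+1}$ are not. Consequently,
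\begin{equation}\label{plateau}
\delta(X_1,X_0)>1,\qquad\delta(X_j,X_{j+1})=1\quad(1\le j<k),\qquad\delta(X_k,X_{k+1})>1.
\end{equation}

\emph{Step 3: raising the potential.} Let $R$ be the lattice square with diagonal $X_0X_{k+1}$. By Lemma~\ref{structure}(c), $\sigma(X)=X+a$ on $R$ for some fixed $a$. All interior vertices of $R$ are thus free, and their light edges are the horizontal and vertical ones. Put $c(X)=\varphi(X)-\frac12|X|^2-a\cdot X$. On $R$,
\[
\delta(X,Y)=c(Y)-c(X)+\tfrac12|Y-X|^2 .
\]
The constraints on the light edges of $R$ therefore say that $c$ is $\lambda$-Lipschitz for the $\ell^1$ distance, with $\lambda=\frac12-\kappa$. By \eqref{plateau}, there is an $\varepsilon>0$ with
\[
c(X_1)=\dots=c(X_k),\qquad\min\bigl(c(X_0),c(X_{k+1})\bigr)\ge c(X_1)+\varepsilon .
\]
Consider the $\lambda$-Lipschitz function
\[
c'(Y)=c(X_1)+\varepsilon-\lambda\min_{1\le j\le k}|Y-X_j|_1 .
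\]
If $Y$ lies on a side of $R$ through $X_0$, then $|Y-X_j|_1\ge|Y-X_0|_1$ for all $j$. Hence $c'(Y)\le c(X_0)-\lambda|Y-X_0|_1\le c(Y)$. The same holds on the two sides through $X_{k+1}$.

Replacing $c$ by $\max(c,c')$ on $R$ thus changes $\varphi$ only at interior vertices of $R$, and keeps it admissible. It raises $\varphi(X_1)$, which contradicts the maximality of $\varphi$.
\end{proof}

\section{The integer superharmonic matrices}\label{s:main}
\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{shift}, $A\in\Gamma(E_\triangle,0)$ if and only if $-B\in\Gamma(E_\triangle,-2)$, where $B=Q-A$.

\emph{Sufficiency.} By \eqref{dense} and Lemma~\ref{closed}, we may assume that $B$ is rational and that $B>P$ for a peak $P$. Suppose that $-B\notin\Gamma(E_\triangle,-2)$. Lemma~\ref{alternative}(b) gives a barrier $-\varphi$, where $\varphi$ has Hessian $B$ and
\[
\sum_{e\in E_\triangle}\lfloor\varphi(X+e)-\varphi(X)\rfloor\le1\qquad\text{for all }X.
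\]
If some $X$ minimized both $\varphi-m\cdot X$ and $\varphi-m'\cdot X$, with $m\neq m'$ in $\Z^2$, the left side would be at least
\[
\sum_{e\in E_\triangle}\max(m\cdot e,m'\cdot e)=\sum_{i=1}^3|(m-m')\cdot e_i|\ge2.
\]
So $\varphi$ is separating, contrary to Lemma~\ref{noseparating}.

\emph{Necessity.} Use the coordinates $(e_i\cdot Be_i)_{i=1,2,3}$ on symmetric matrices. Let $\pi$ be the projection along $(1,1,1)$, which is a positive definite matrix. Integer matrices with $\tau=0$ correspond to integer vectors with sum zero. Their projections form a lattice. Its Voronoi cell is the hexagon $V$ in which the three coordinates differ pairwise by at most one. We can thus choose $Q$ with $\pi(B)\in V$.

The vertices of $V$ are, in alternation, the points $\pi(P_i)$ and $\pi(P_i+P_j)$. Let $\Sigma$ be the union of
\begin{itemize}
\item the gasket $\cG$,
\item the segments joining the peak of each inner circle to the points of that circle,
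\item the segments joining each $P_i$ to the points of the corresponding side of $T$.
\end{itemize}
Then $\Sigma\subset\cB$, and every point of $\Sigma$ is $\le$ some point of $\cG$.

We claim that $V\subset\pi(\Sigma)$. The map $\pi$ is injective on $\cH$. The projection of an inner circle is thus a Jordan curve, and the segments contract it to a point within $\pi(\Sigma)$. So the region it encloses lies in $\pi(\Sigma)$, and hence $\pi(T)\subset\pi(\Sigma)$. The third family of segments deforms $\partial V$ into $\pi(\partial T)$. Therefore $\partial V$ is contractible in $\pi(\Sigma)$, which proves the claim.

Now suppose that $\pi(B)\in V$ and $B\notin\cB$. Choose $B_1\in\Sigma$ with $\pi(B_1)=\pi(B)$. Since $\cB$ is upward closed, $B<B_1$, and so $B<B_2$ for some $B_2\in\cG$. Rigid points are dense in every inner circle, and these circles are dense in $\cG$. We may thus take $B_2$ to be rigid and off the sides of $T$. By Lemma~\ref{upper}, $-B\notin\Gamma(E_\triangle,-2)$.
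\end{proof}

The argument shows that $Q-\Sigma\subset\partial\Gamma(E_\triangle,0)$, and that these sets cover the boundary as $Q$ varies. It also gives the maximality claimed in the Introduction. Let $P$ be one of the peaks in $\Sigma$, and let $B\le P$ with $B\ne P$. As $B_2\in\cG$ moves along the circle of $P$, the rank-one matrix $B_2-P$ changes direction. So $B<B_2$ for some such $B_2$, and $Q-B$ is not integer superharmonic.

\section{Sparse backgrounds and harmonic dynamics}\label{s:limits}
\begin{proof}[Proof of Theorem~\ref{universal}]
For $b=-\mathbf 1_{N\Z^2}$, a tame function $-\varphi$ is a barrier if and only if
\begin{equation}\label{sparse}
\sum_{e\in E}\lfloor\varphi(x+e)-\varphi(x)\rfloor\le\mathbf 1_{N\Z^2}(x)-1\qquad\text{for all }x.
\end{equation}

Let $B\in\cB$. As before, we may assume that $B$ is rational and strictly larger than a peak. If $-B/N\notin\Gamma_N$, there is a tame $\varphi$ with Hessian $B/N$ satisfying \eqref{sparse}. At a minimizer of $\varphi-m\cdot x$, $m\in\Z^2$, the left side of \eqref{sparse} is nonnegative. It is positive if the point is a minimizer for two different $m$. So all minimizers lie in $N\Z^2$, and none of them is shared. Then $X\mapsto\varphi(NX)/N$ is separating with Hessian $B$, contrary to Lemma~\ref{noseparating}.

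Now let $B\notin\cB$. We first find a rigid $B'>B$. Each ray from $B$ in a positive definite direction meets $\cH$ exactly once. The open set $U=\{B'\in\cH:B'>B\}$ is therefore nonempty and connected.

Suppose that $U$ contains no rigid point. By the proof of Theorem~\ref{rigid}, it then meets the disc of a peak $P$ in whose boundary rigid points are dense. Being connected, $U$ lies inside this disc. Given a unit vector $v$ and $\varepsilon>0$, put $s=\varepsilon+\max(-v\cdot Bv,0)$. For large $t$, the matrix $B+sI+t\,v^\perp(v^\perp)^T$ is positive definite with determinant at least one. It thus dominates a point of $U$, and hence $P$. It follows that
\[
v\cdot Pv\le\max(v\cdot Bv,0)\qquad\text{for all }v.
\]
Since $v\cdot Pv>0$ for a dense set of $v$, we get $B\ge P$, a contradiction.

So let $B'>B$ be rigid. Take $\psi$ with Hessian $B'$ as in Lemma~\ref{smooth}, and put $\varphi(x)=N\psi(x/N)$. A pair $\pm e$ contributes $\#(\Z\cap I_e)-1$ to the left side of \eqref{sparse}, where
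\[
I_e=[\varphi(x)-\varphi(x-e),\ \varphi(x+e)-\varphi(x)].
\]
These intervals have length $O(1/N)$. For large $N$, the left side is therefore at most zero, and it vanishes only if $I_{e_1}$ and $I_{e_2}$ contain integers $m_1$ and $m_2$.

In that case $\nabla\psi(x/N)=m+O(1/N)$, so $z=x-NX_m\in\Z^2$ is bounded. By Lemma~\ref{smooth}(ii),
\[
I_{e_j}=m_j+\tfrac{\varepsilon}{N}\,[2z_j-1,\,2z_j+1],
\]
which forces $z=0$ and $x\in N\Z^2$. Thus \eqref{sparse} holds, and Lemma~\ref{alternative}(a) gives $-B/N\notin\Gamma_N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dynamics}]
Put $b=5-h$, $A=M+\rho C$ and $U=q_A-\rho r^2$. Then $A\in\Gamma(E_\triangle,b)$, and no $A'>A$ lies in this set. At the outer neighbors of $\Omega_r$, we have $U=q_M+O(r)$. Let $s^0$ be the initial configuration, and write $s_r=s^0+\Delta_{\Omega_r}u$. We show that $u=U+o(r^2)$ uniformly.

Add an integer constant to a supersolution with growth $A$. This gives a supersolution $v=U+o(r^2)$ with $v\ge q_M$ at the outer neighbors. Then $s^0+\Delta_{\Omega_r}v\le5$, and the least action principle \cite{FLP} gives $u\le v$. Indeed, suppose that $u-v$ has a positive maximum, attained on the set $F$. Then $s_r(x)$ is smaller than the number of neighbors of $x$ in $F$, for every $x\in F$. A recurrent configuration contains no such subconfiguration \cite{Dhar}.

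For the other bound, choose a rational $A'$ with $A<A'<A+\varepsilon I$. By Lemma~\ref{alternative}(b), there is a barrier $w$ with Hessian $A'$. After adding a constant, $w=U+O(\varepsilon r^2)$ on $\Omega_r$ for large $r$, and $w\le q_M-2$ at the outer neighbors. If $u-w$ had a negative minimum at $x\in\Omega_r$, we would get
\[
s_r(x)\ge h+\up w(x)\ge h+b+1=6,
\]
contradicting stability. So $u\ge w$.

Since $\varepsilon$ is arbitrary, $u=U+o(r^2)$. We have $\Delta U=\rho\,\tau(C)$, and $s_r=h+\Delta u$ away from the boundary. Summation by parts against smooth compactly supported test functions, together with $0\le s_r\le5$, gives the claim.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} A. A. Aliev and N. S. Kalinin, Convergence of a sandpile on a triangular lattice under rescaling, \emph{Sb. Math.} 214 (2023), 1651--1673.
\bibitem{BTW} P. Bak, C. Tang and K. Wiesenfeld, Self-organized criticality: an explanation of the $1/f$ noise, \emph{Phys. Rev. Lett.} 59 (1987), 381--384.
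\bibitem{BN} M. Baker and S. Norine, Riemann--Roch and Abel--Jacobi theory on a finite graph, \emph{Adv. Math.} 215 (2007), 766--788.
\bibitem{BR} A. Bou-Rabee, Integer superharmonic matrices on the $F$-lattice, arXiv:2110.07556.
\bibitem{Dhar} D. Dhar, Self-organized critical state of sandpile automaton models, \emph{Phys. Rev. Lett.} 64 (1990), 1613--1616.
\bibitem{FLP} A. Fey, L. Levine and Y. Peres, Growth rates and explosions in sandpiles, \emph{J. Stat. Phys.} 138 (2010), 143--159.
\bibitem{GLMWY} R. L. Graham, J. C. Lagarias, C. L. Mallows, A. R. Wilks and C. H. Yan, Apollonian circle packings: geometry and group theory I. The Apollonian group, \emph{Discrete Comput. Geom.} 34 (2005), 547--585.
\bibitem{KLSS} N. Kalinin, E. Lupercio, H. Serrano and M. Shkolnikov, Many-point tropical relaxation and the Monge--Amp\`ere equation, arXiv:2607.25878.
\bibitem{KS} N. Kalinin and M. Shkolnikov, Tropical curves in sandpiles, \emph{C. R. Math.} 354 (2016), 125--130.
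\bibitem{LMW} J. C. Lagarias, C. L. Mallows and A. R. Wilks, Beyond the Descartes circle theorem, \emph{Amer. Math. Monthly} 109 (2002), 338--361.
\bibitem{LS1} M. Lang and M. Shkolnikov, Harmonic dynamics of the abelian sandpile, \emph{Proc. Natl. Acad. Sci. USA} 116 (2019), 2821--2830.
\bibitem{LS2} M. Lang and M. Shkolnikov, Sandpile monomorphisms and limits, arXiv:1904.12209.
\bibitem{LPS1} L. Levine, W. Pegden and C. K. Smart, Apollonian structure in the Abelian sandpile, \emph{Geom. Funct. Anal.} 26 (2016), 306--336.
\bibitem{LPS2} L. Levine, W. Pegden and C. K. Smart, The Apollonian structure of integer superharmonic matrices, \emph{Ann. of Math.} 186 (2017), 1--67.
\bibitem{LuS} E. Lupercio and M. Shkolnikov, Symmetry emergence in self-organized criticality, arXiv:2608.13500.
\bibitem{Mel} A. Melchionna, The sandpile identity element on an ellipse, arXiv:2007.05792.
\bibitem{PS} W. Pegden and C. K. Smart, Convergence of the Abelian sandpile, \emph{Duke Math. J.} 162 (2013), 627--642.
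\end{thebibliography}
\end{document}
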